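\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[text={6in,9.5in}]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\setlist{topsep=3pt,itemsep=0pt}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{obs}[theorem]{Observation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\err}{\mathsf{err}}
\newcommand{\last}{\mathsf{last}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\var}{\mathsf{var}}
\newcommand{\refresh}{\mathsf{refresh}}
\newcommand{\spread}{\mathsf{spread}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\poly}{\mathrm{poly}}

\begin{document}

\title{The Power of One Local Operation: Spectral Sparsifiers with Polylogarithmic Worst-Case Update Time against Adaptive Adversaries}
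\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how to maintain a spectral sparsifier of a graph whose edges are inserted and deleted by an adaptive adversary. For polynomially bounded weights, we explicitly maintain a $(1\pm\epsilon)$-spectral sparsifier with $\tilde O(n/\epsilon^2)$ edges in $\tilde O(1/\epsilon^2)$ \emph{worst-case} update time. The adversary may see every random bit used so far. Earlier adaptive algorithms with polylogarithmic update time had either an amortized time bound or a polylogarithmic approximation factor. Our result answers a question that Abraham, Durfee, Koutis, Krinninger and Peng \cite{ADKKP16} asked for the weaker oblivious adversary.

Next we consider directed graphs. We obtain the same bounds for directed spectral sparsifiers, which include Eulerian sparsifiers. For this problem, accuracy $\epsilon$ with polylogarithmic update time was known only with amortization and against an oblivious adversary.

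Both results rest on a local search. After an edge changes, we resample the edges at one of its endpoints, and then at the one vertex whose degree is least accurate. The analysis resembles the way Guo, Kulkarni, Li and Xian \cite{GKLX20} count local operations in online facility location. We apply our count to every window of time, which turns an amortized bound into a worst-case one.
\end{abstract}

\section{Introduction}
\label{sec:intro}
In the \emph{spectral sparsification problem}, the input is an undirected graph $G=(V,E,w)$ with $n$ vertices and positive edge weights, and a number $\epsilon\in(0,1)$. The Laplacian $L_G$ is the symmetric matrix with $x^\top L_Gx=\sum_{uv\in E}w_{uv}(x_u-x_v)^2$. We look for a reweighted subgraph $H$ with few edges such that
\[
(1-\epsilon)\,x^\top L_Gx\;\le\; x^\top L_Hx\;\le\;(1+\epsilon)\,x^\top L_Gx\qquad\text{for every }x\in\R^V.
\]
Such an $H$ is a \emph{$(1\pm\epsilon)$-spectral sparsifier} \cite{ST11}. It approximates every cut and every effective resistance of $G$, so algorithms for cuts and for Laplacian systems can work on $H$ in place of $G$. The static problem is well understood. Sampling gives $O(n\log n/\epsilon^2)$ edges in nearly linear time \cite{SS11}, and $O(n/\epsilon^2)$ edges always suffice \cite{BSS12}.

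Abraham {\em et al.}~\cite{ADKKP16} introduced the \emph{fully dynamic} problem, in which edges are inserted and deleted one at a time. They maintain a $(1\pm\epsilon)$-spectral sparsifier in $\poly(\log n,1/\epsilon)$ update time. This guarantee has two limitations. The time bound is \emph{amortized}, so a single update may be slow and may rewrite much of the sparsifier. Also, the adversary is \emph{oblivious}: it fixes all updates in advance. Both limitations matter when the sparsifier is part of a larger dynamic algorithm, which has to process every change of $H$ and may choose its next update by looking at $H$.

Abraham {\em et al.}\ asked whether the time bound can be made worst-case. Bernstein {\em et al.}~\cite{BBG22} came close. Against an oblivious adversary, and for $\epsilon\ge1/\poly\log n$, they obtained size $n2^{O(\sqrt{\log n})}$ and worst-case update time $2^{O(\log^{3/4}n)}$. They also gave the first algorithm against an \emph{adaptive} adversary, with a polylogarithmic approximation factor and polylogarithmic amortized update time.

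The adaptive result has since been improved in two directions. Meierhans, Probst Gutenberg and Saranurak \cite{MPS25} made the update time worst-case, but the approximation factor stayed polylogarithmic. In the other direction, Goranci {\em et al.}~\cite{GKPZZ26} reached accuracy $1\pm\epsilon$ for insertions only. A very recent preprint \cite{ASR26} reaches it for insertions and deletions in $\poly(\log n,1/\epsilon)$ amortized time, which answers a question of Beimel {\em et al.}~\cite{BKMNSS22}. This leaves the following question.

\vspace{2mm}
{\em Can one have accuracy $1\pm\epsilon$, polylogarithmic worst-case update time and an adaptive adversary, all at once?}
\vspace{2mm}

Our first theorem gives a positive answer. Throughout, the graph starts empty and its weights lie in $[1,W]$. The notation $\tilde O(\cdot)$ hides factors polylogarithmic in $n$, and $c\ge1$ is an arbitrary constant.

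\begin{theorem}
\label{thm:main}
There is a randomized algorithm that explicitly maintains a $(1\pm\epsilon)$-spectral sparsifier with $\tilde O(n\epsilon^{-2}\log(2W))$ edges under edge insertions and deletions, in $\tilde O(\epsilon^{-2})$ worst-case update time. Against an adaptive adversary that makes at most $n^c$ updates, it is correct at all times with probability at least $1-n^{-c}$.
\end{theorem}

Since $H$ is stored explicitly, the \emph{recourse} (the number of changes to $H$ per update) is also $\tilde O(\epsilon^{-2})$ in the worst case. Theorem~\ref{thm:main} improves the approximation factor of \cite{MPS25} from polylogarithmic to $1\pm\epsilon$, and it removes the amortization from \cite{ASR26}. Our proof does not use the latter result. We know of no earlier statement of the theorem even for an oblivious adversary, although for that adversary the pruning algorithm of \cite{MPS25} supplies the main missing tool.

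\medskip
Our second result concerns directed graphs. The directed Laplacian of $G$ is $\vec L_G=\sum_{(u,v)\in E}w_{uv}(\mathbf e_u-\mathbf e_v)\mathbf e_u^\top$, where $\mathbf e_u$ is a standard unit vector. Let $L_G$ be the Laplacian obtained by forgetting directions. We call a weighted digraph $H$ on $V$ a \emph{directed $\epsilon$-sparsifier} of $G$ if
\[
\big|x^\top(\vec L_H-\vec L_G)y\big|\le\epsilon\sqrt{x^\top L_Gx\cdot y^\top L_Gy}\qquad\text{for all }x,y\in\R^V.
\]
Taking $y=\mathbf 1$ shows that every vertex has the same \emph{imbalance} (out-weight minus in-weight) in $H$ and in $G$. Thus $H$ is Eulerian whenever $G$ is. In that case the definition agrees, up to a factor of $2$ in $\epsilon$, with that of Cohen {\em et al.}~\cite{CKPPRSV17}, which underlies fast solvers for directed Laplacians. As in their work, $H$ need not be a subgraph.

Zhao \cite{Zhao25} extended the definition to all digraphs and maintained such sparsifiers in $\tilde O(\epsilon^{-2})$ amortized time against an oblivious adversary. Against an adaptive adversary, that paper gives a constant-factor approximation for partially symmetrized graphs, again in amortized time. We remove all of these restrictions.

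\begin{theorem}
\label{thm:directed}
A directed $\epsilon$-sparsifier of a digraph undergoing arc insertions and deletions can be explicitly maintained against an adaptive adversary, with the same size, worst-case update time and success probability as in Theorem~\ref{thm:main}.
\end{theorem}

\medskip
We derive both theorems from a result with additive error, which needs no assumption on expansion. Here $A_G$ is the weighted adjacency matrix, $\deg_G(v)$ is the weighted degree, and $\|\cdot\|$ is the spectral norm.

\begin{theorem}
\label{thm:additive}
Let $N$ be a sufficiently large integer and let $\gamma\in[1/N,1]$. Let $G$ be a simple graph on a set $X$ of at most $N$ vertices, with weights in $(1/2,1]$, that starts empty and undergoes at most $N$ adaptive updates. Suppose that no vertex ever has more than $\Delta$ edges, where $\Delta$ is given. For some $k=O(\gamma^{-2}\log^3N)$, one can maintain a reweighted subgraph $H$ with at most $k|X|$ edges such that the following holds with probability at least $1-1/N$. Every update takes $O(k\log N)$ time and changes $O(k)$ edges of $H$, and after every update
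\[
\max_{v\in X}|\deg_H(v)-\deg_G(v)|\le\gamma\Delta\qquad\text{and}\qquad\|A_H-A_G\|\le\gamma\Delta .
\]
The initialization takes $O(|X|)$ time.
\end{theorem}

\subsection{Our Techniques}
Our analysis resembles that of online facility location by Guo {\em et al.}~\cite{GKLX20}. Their algorithm performs a local operation only if it is \emph{$\phi$-efficient}, meaning that it gains more than $\phi$ per change. Their key lemma bounds the total cost increase caused by arrivals. Dividing this total by $\phi$ bounds the number of changes.

Our accounting is similar. Our cost is the largest error in a vertex degree, divided by $\Delta$. Our local operation \emph{refreshes} a vertex: it discards all samples at that vertex and draws $k$ new ones. Resampling at a vertex also appears in \cite{BBG22}, where it follows a schedule and loses a polylogarithmic factor. The difficulty is that a refresh repairs one degree while it disturbs up to $\Theta(k)$ others. Our key lemma shows that these disturbances mostly cancel. During any $s$ consecutive refreshes, any $s$ vertices together accumulate an error of only $O(\alpha s)$, where $\alpha\approx\sqrt{(\log N)/k}$. The reason is that $O(s\log N)$ bits describe the relevant choices, whereas a larger error has probability $\exp(-\Omega(\alpha^2ks))$. Counting the choices of an adaptive adversary in this way is close in spirit to the dynamic local lemma of Haeupler {\em et al.}~\cite{HMRST26} and to the entropy compression of Assadi and Yazdanyar \cite{AY26}.

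As in \cite{GKLX20}, it follows that only an $O(\alpha/\phi)$ fraction of the operations can be $\phi$-efficient. We have this bound in \emph{every} window, and that gives a worst-case guarantee. We refresh the worst vertex once per update, as in the cup game of Dietz and Sleator \cite{DS87}. While the cost is above $(j+1)\phi$, all these refreshes are efficient relative to the last moment at which the cost was at most $j\phi$. So the time spent above successive multiples of $\phi$ shrinks geometrically, and the cost stays $O(\phi\log N)$. Once degrees are under control, a second counting argument bounds the spectral error. It uses the rounding to powers of two of Bilu and Linial \cite{BL06}.

On an expander, additive error implies multiplicative error. Like \cite{ST11,BBG22}, we therefore decompose the graph into expanders, using \cite{SW19} and the worst-case pruning of \cite{MPS25}. We rebuild decompositions in the background, following \cite{OvL81}. Old and new decompositions overlap, so pruning in one could set off more pruning in another. We avoid this by separating the edges that \emph{certify} expansion from the edges that are \emph{being sparsified}. Certificates react only to the adversary's deletions. The edges being sparsified can move one at a time, because Theorem~\ref{thm:additive} allows insertions and does not need them to form an expander.

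\section{Preliminaries}
\label{sec:prelim}
Logarithms are in base $2$ unless written $\ln$. For integers $a\le b$, the interval $(a,b]$ is the set $\{a+1,\dots,b\}$. The norm of a vector is its Euclidean norm. We use two clocks: a \emph{time} is the index of an update, and a \emph{moment} is the index of a refresh inside one instance of the local search.

\subsection{Expanders}
The volume of a vertex set in an unweighted graph is the sum of its degrees. The graph is a \emph{$\psi$-expander} if every cut has at least $\psi$ times as many edges as the smaller of the volumes of its two sides. We use the following two results. In them, the tilde hides factors polylogarithmic in $m$.

\begin{theorem}[Saranurak and Wang \cite{SW19}]
\label{thm:decomposition}
Given $\psi\in(0,1)$ and a graph with $m$ edges and no isolated vertex, a randomized algorithm finds the following in time $O(m\log^4m/\psi)$, with high probability in $m$: a partition of the vertices in which every part induces a connected $\psi$-expander, and $O(\psi m\log^3m)$ edges join different parts.
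\end{theorem}

\begin{theorem}[Meierhans, Probst Gutenberg and Saranurak \cite{MPS25}]
\label{thm:pruning}
Let a $\psi$-expander with $m$ edges undergo up to $\tilde\Omega(\psi m)$ edge deletions. A deterministic algorithm processes each deletion in time $\tilde O(1/\psi^2)$ and \emph{prunes} $\tilde O(1/\psi^2)$ vertices per deletion, so that the unpruned vertices always induce an $\tilde\Omega(\psi)$-expander in the current graph.
\end{theorem}

We also need two standard facts. First, there is a constant $h>0$ such that for every $\Delta\ge2$ one can build, in time $O(\Delta)$, a graph on $\Delta$ vertices of degree at most $9$ in which at least $h|S|$ edges leave every set $S$ with $|S|\le\Delta/2$ (see \cite{CGLNPS20}). We call this graph a \emph{cloud}. Second, by Cheeger's inequality, a $\psi$-expander $K$ without isolated vertices satisfies
\begin{equation}
\label{eq:cheeger}
\min_{\mu\in\R}\sum_{a\in V(K)}(z_a-\mu)^2\le\frac2{\psi^2}\sum_{ab\in E(K)}(z_a-z_b)^2\qquad\text{for every }z\in\R^{V(K)}.
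\end{equation}

\subsection{Specifying Updates and Output}
An update inserts or deletes one weighted edge. There are no loops, and there is at most one edge per pair of vertices (per ordered pair, in the directed case). An edge that is deleted and inserted again counts as a new edge. The adversary chooses each update knowing all random bits drawn so far, but not the future ones. Arithmetic on weights and drawing a random integer take unit time.

We describe $H$ as a multigraph. A dictionary can merge parallel edges in $O(\log n)$ time per change. We prove that the time bounds hold with high probability. Declaring failure when an update exceeds its budget makes them hold always. We assume $\epsilon\ge1/n$, since otherwise we can take $H=G$.

\subsection{Useful Lemmas}
The two lemmas below are proved in Appendix~\ref{appendix:helpers}. The first is a standard inequality of Freedman type.

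\begin{lemma}
\label{lemma:martingale}
Let $\xi_1,\dots,\xi_m\in[-1,1]$ be random variables adapted to a filtration, and let $\E_j$ denote expectation conditioned on everything before $\xi_j$. For every $z>0$,
\[
\Pr\Big[\Big|\sum_j(\xi_j-\E_j\xi_j)\Big|>\sum_j\E_j[\xi_j^2]+z\Big]\le2e^{-z}.
\]
\end{lemma}

\begin{lemma}
\label{lemma:patch}
Fix $B>0$. Let $Y$ be a set of at most $N$ points, initially empty, and let $b\in[-B,B]^Y$ have sum $0$. Suppose that $Y$ and $b$ change in batches, each of which preserves these conditions. One can deterministically maintain a digraph on $Y$ with arc weights in $[0,B]$, in which every $v\in Y$ has imbalance $b_v$ and at most five incident arcs. A batch that adds, removes or modifies $j$ points takes $O(j\log^2N)$ time.
\end{lemma}

\paragraph{Organization} Section~\ref{sec:local} analyzes the local search and proves Theorem~\ref{thm:additive}. Section~\ref{sec:cover} builds the certificates of expansion. We combine the two in Section~\ref{sec:main} to obtain Theorem~\ref{thm:main}, and in Section~\ref{sec:directed} to obtain Theorem~\ref{thm:directed}. Section~\ref{sec:open} lists what remains open.

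\section{$\gamma\Delta$-Additive Sparsifiers via Local Search}
\label{sec:local}
The goal of this section is Theorem~\ref{thm:additive}.

\subsection{The Algorithm}
Let $\alpha$ be the largest power of $1/2$ with $78\alpha(\log N+3)\le\gamma$, and let $k=\lceil12\alpha^{-2}\ln(3N)\rceil$. The graph $H$ is a multiset of \emph{samples}, each of which is a reweighted copy of an edge of $G$. The only local operation is Algorithm~\ref{alg:refresh}. Algorithm~\ref{alg:update} handles an update with two refreshes, and we call the second one \emph{greedy}.

\begin{algorithm}[htb]
\caption{$\refresh(v)$}\label{alg:refresh}
\begin{algorithmic}[1]
\State remove from $H$ all samples incident to $v$, whichever endpoint drew them
\For{$j\gets1$ to $k$}
\State draw $i$ uniformly from $\{1,\dots,\Delta\}$
\If{$v$ has an $i$-th edge $e$ in $G$} add a copy of $e$ with weight $w_e\Delta/k$ to $H$
\EndIf
\EndFor
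\end{algorithmic}
\end{algorithm}

\begin{algorithm}[htb]
\caption{Handling the insertion or deletion of an edge $e$}\label{alg:update}
\begin{algorithmic}[1]
\State apply the update to $G$, and call $\refresh(u)$ for one endpoint $u$ of $e$
\State call $\refresh(v)$ for a vertex $v$ that maximizes $|\deg_H(v)-\deg_G(v)|$
\end{algorithmic}
\end{algorithm}

The first refresh removes all copies of a deleted edge, so $H$ is a reweighted subgraph of $G$. Each sample in $H$ was drawn in the most recent refresh of one of its endpoints, so there are at most $k|X|$ samples.

For the analysis, we pad the input with updates that leave $G$ unchanged until there are exactly $N$ updates. The refreshes then take place at moments $1,\dots,2N$, and the greedy ones at the even moments. Let $v_t$ be the vertex refreshed at moment $t$. Let $G_t$ and $H_t$ be the graphs just after that refresh, with $G_0$ and $H_0$ empty. Define
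\[
M_t=\frac{A_{H_t}-A_{G_t}}{\Delta},\qquad \err_t(u)=\sum_{v\in X}M_t(u,v),\qquad \cost_t=\max_{u\in X}|\err_t(u)|.
\]
The matrix $M_t$ is symmetric and has zero diagonal. Let $Z_t\in\R^X$ be its row $v_t$, and let $Z_0=0$. Let $\last_t(u)$ be the last moment in $(0,t]$ at which $u$ was refreshed, or $0$ if there is none. Whenever an edge changes in $G$ or in $H$, one of its endpoints is refreshed. This gives the following.

\begin{obs}
\label{obs:entries}
The matrices $M_t$ and $M_{t-1}$ agree outside row and column $v_t$. If $u\ne v$ and $p=\last_t(v)\ge\last_t(u)$, then $M_t(u,v)=Z_p(u)$, and $uv$ is an edge of $G_t$ if and only if it is an edge of $G_p$.
\end{obs}

\subsection{Linear Tests on the Samples}
By Observation~\ref{obs:entries}, the errors we care about are linear in $Z_1,\dots,Z_{2N}$. A \emph{test} is a sequence $g=(g_1,\dots,g_{2N})$ of vectors in $[-1/\alpha,1/\alpha]^X$. With it we associate the random variables
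\[
\val(g)=\sum_t\langle g_t,Z_t\rangle,\qquad \var(g)=\frac1\Delta\sum_t\ \sum_{u:\,uv_t\in G_t}g_t(u)^2 .
\]

\begin{lemma}
\label{lemma:tests}
For every integer $s\ge1$, let $\mathcal T_s$ be a non-random set of at most $(3N)^{9s}$ tests. With probability at least $1-\frac1{3N}$, we have $|\val(g)|\le\alpha(\var(g)+s)$ for all $s$ and all $g\in\mathcal T_s$.
\end{lemma}
\begin{proof}
Condition on everything that precedes the draws at moment $t$. This fixes $G_t$ and $v_t$. Then $Z_t=\frac1k\sum_{j=1}^k(Y_{t,j}-\E Y_{t,j})$ for independent vectors $Y_{t,j}$. Each of them equals $w_{uv_t}\mathbf e_u$ with probability $1/\Delta$ for every neighbor $u$ of $v_t$, and equals $0$ otherwise.

Fix $g\in\mathcal T_s$ and apply Lemma~\ref{lemma:martingale} to the variables $\alpha\langle g_t,Y_{t,j}\rangle\in[-1,1]$. Their centered sum is $\alpha k\cdot\val(g)$, and their conditional second moments add up to at most $\alpha^2k\cdot\var(g)$. With $z=\alpha^2ks\ge12s\ln(3N)$, we see that $g$ violates the claim with probability at most $2(3N)^{-12s}$. Finally, $\sum_{s\ge1}2(3N)^{-3s}\le\frac1{3N}$.
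\end{proof}

We apply Lemma~\ref{lemma:tests} three times. For the first application, let $\mathcal T_1$ consist of the $2N$ tests in which one $g_t$ is the all-ones vector and the others are zero. Such a test has $\var(g)\le1$. So with probability at least $1-\frac1{3N}$, every refresh leaves its own vertex with a small error:
\begin{equation}
\label{eq:fresh}
|\err_t(v_t)|\le2\alpha\qquad\text{for all }t\ge1.
\end{equation}

\subsection{Bounding Number of Efficient Operations in One Window}
A \emph{window} is an interval $(a,b]$ of moments. An \emph{idle period} in the window is a triple $(u,p,q)$ with $a\le p<q\le b$ such that $u$ is not refreshed during $(p,q]$. A collection of idle periods is \emph{disjoint} if periods with the same vertex have disjoint intervals $(p,q]$. Periods with different vertices may overlap. Here is our key lemma.

\begin{lemma}
\label{lemma:key}
With probability at least $1-\frac1{3N}$, the following holds for every $s$, every window of length $s$, and every disjoint collection of $m\le s$ idle periods $(u_i,p_i,q_i)$ in that window:
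\[
\sum_{i=1}^m\big|\err_{q_i}(u_i)-\err_{p_i}(u_i)\big|\le13\alpha s .
\]
\end{lemma}
\begin{proof}
Let the window be $(a,a+s]$, and let $\sigma_i\in\{-1,1\}$ be the sign of the $i$-th difference. For $t\in(p_i,q_i]$ we have $v_t\ne u_i$, so only the entry in column $v_t$ of row $u_i$ can change at moment $t$. The left-hand side therefore equals
\begin{equation}
\label{eq:telescope}
\sum_{i=1}^m\ \sum_{t\in(p_i,q_i]}\sigma_i\big(M_t(u_i,v_t)-M_{t-1}(u_i,v_t)\big).
\end{equation}
By disjointness, each pair $(t,u_i)$ occurs at most once in this sum.

We rewrite \eqref{eq:telescope} using Observation~\ref{obs:entries}. The \emph{new} entry $M_t(u_i,v_t)$ is $Z_t(u_i)$. The \emph{old} entry $M_{t-1}(u_i,v_t)$ is $Z_{t'}(u')$, where $t'=\max\{\last_{t-1}(u_i),\last_{t-1}(v_t)\}$ and $u'$ is the one of the two vertices with the smaller value of $\last_{t-1}$. If $t'=0$, the old entry is zero and we drop it.

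A coordinate $Z_{t'}(u')$ occurs at most once as a new entry. It also occurs at most once as an old entry. Indeed, in such an occurrence $\{u_i,v_t\}=\{u',v_{t'}\}$, and $t$ must be the first moment after $t'$ at which one of these two vertices is refreshed. This determines $t$ and $u_i$. Hence \eqref{eq:telescope} equals $\val(g)$ for a test $g$ with entries in $[-2,2]$.

If $g_t\ne0$, then either $t$ lies in the window, or $t=\last_a(v)$ for one of the at most $2s$ vertices $v\in\{v_{a+1},\dots,v_{a+s},u_1,\dots,u_m\}$. So at most $3s$ of the vectors $g_t$ are nonzero. Each vertex has at most $\Delta$ neighbors, and thus $\var(g)\le12s$.

The test $g$ is determined by the following data:
\begin{itemize}
\item the numbers $a$ and $m$;
\item the pair $(v_t,\last_a(v_t))$ for each $t$ in the window;
\item the tuple $(u_i,\last_a(u_i),p_i,q_i,\sigma_i)$ for each $i\le m$.
\end{itemize}
These are at most $7s+2\le9s$ symbols, each with at most $3N$ possible values. Let $\mathcal T_s$ be the set of all tests that arise in this way from a window of length $s$ in \emph{any} execution. This set is not random, and $|\mathcal T_s|\le(3N)^{9s}$. By Lemma~\ref{lemma:tests}, with the stated probability every sum \eqref{eq:telescope} is at most $\alpha(12s+s)$.
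\end{proof}

From here on we assume that \eqref{eq:fresh} and the conclusion of Lemma~\ref{lemma:key} hold. The next definition is our counterpart of the efficient operations of \cite{GKLX20}.

\begin{definition}[Efficient refreshes]
Let $\theta\ge2\alpha$ and $\phi>0$. The refresh at moment $t$ is \emph{$\phi$-efficient above $\theta$} if $|\err_{t-1}(v_t)|>\theta+\phi$.
\end{definition}

By \eqref{eq:fresh}, such a refresh lowers the absolute error of $v_t$ by more than $\phi$. We charge this gain to the idle period that precedes it.

\begin{lemma}
\label{lemma:efficient}
Let $(a,b]$ be a window and let $\theta\ge\max\{\cost_a,2\alpha\}$. At most $13\alpha(b-a)/\phi$ refreshes in the window are $\phi$-efficient above $\theta$.
\end{lemma}
\begin{proof}
For such a refresh at moment $t$, let $u=v_t$, $q=t-1$ and $p=\max\{a,\last_q(u)\}$. If $p=a$, then $|\err_p(u)|\le\cost_a\le\theta$. Otherwise $u=v_p$, and \eqref{eq:fresh} gives $|\err_p(u)|\le\theta$ again. Therefore $|\err_q(u)-\err_p(u)|>\phi$. In particular $p<q$, and $(u,p,q)$ is an idle period in the window. The period of any later refresh of $u$ has its left end at least $t$, so these periods are disjoint. There are at most $b-a$ of them, and Lemma~\ref{lemma:key} gives the claim.
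\end{proof}

\subsection{Bounding the Cost at Every Moment}

\begin{lemma}
\label{lemma:cost}
We have $\cost_t\le\gamma$ for every moment $t$.
\end{lemma}
\begin{proof}
Let $\phi=78\alpha$ and $J=\lfloor\log N\rfloor+2$. We first show that the cost is at most $J\phi$ at all odd moments. Suppose that $\cost_{b-1}>J\phi$ for some even $b\le2N$. For $j=1,\dots,J$, let $a_j$ be the last moment before $b$ at which the cost is at most $j\phi$. It exists because $\cost_0=0$. Then $a_1\le\dots\le a_J\le b-2$. Write $s_j=b-a_j\ge2$.

Fix $j<J$, and consider an even moment $t$ with $a_{j+1}+2\le t\le b$. Its refresh is greedy, so
\[
|\err_{t-1}(v_t)|=\cost_{t-1}>(j+1)\phi .
\]
This refresh is therefore $\phi$-efficient above $j\phi$. There are $\lfloor s_{j+1}/2\rfloor\ge s_{j+1}/3$ such moments, and all of them lie in $(a_j,b]$. Lemma~\ref{lemma:efficient} with $\theta=j\phi$ gives
\[
\frac{s_{j+1}}3\le\frac{13\alpha s_j}{\phi}=\frac{s_j}6 .
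\]
So $s_j\ge2s_{j+1}$ for every $j<J$, and $s_1\ge2^J>2N$. This is impossible.

Now let $t\ge2$ be even. The vertex $v_t$ is covered by \eqref{eq:fresh}. For any other vertex $u$, Lemma~\ref{lemma:key} with $s=1$ gives $|\err_t(u)|\le\cost_{t-1}+13\alpha$. Hence at every moment the cost is at most $(J+1)\phi\le\gamma$.
\end{proof}

\subsection{Bounding the Spectral Error}

\begin{lemma}
\label{lemma:spectral}
With probability at least $1-\frac1{3N}$, every moment $t$ with $\cost_t\le1$ has $\|M_t\|\le44\alpha$.
\end{lemma}
\begin{proof}
Let $r=\log(1/\alpha)$. This is an integer, and $r+1\le N$ because $\gamma\ge1/N$ and $N$ is large. We first consider a vector $y\in\R^X$ whose nonzero entries are of the form $\pm2^i$ with $i\in\mathbb Z$. The \emph{level} of a vertex $v$ with $y_v\ne0$ is $\log|y_v|$. A pair of such vertices is \emph{near} if their levels differ by at most $r$, and \emph{far} otherwise.

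We start with the near pairs. Let $S_i$ be the set of vertices with level in $[i,i+r]$, and put $z_v=y_v/2^i$ for $v\in S_i$. Let $\Pi_i$ be the set of unordered pairs in $S_i$ whose smaller level is exactly $i$. Every near pair lies in exactly one $\Pi_i$. Define
\[
Q_i=\sum_{\{u,v\}\in\Pi_i}z_uz_vM_t(u,v).
\]
For each $\{u,v\}\in\Pi_i$ with $p=\last_t(v)>\last_t(u)$, set $g_p(u)=z_uz_v$, and let all other entries of $g$ be zero. Different pairs set different entries, because $p$ determines $v$. One of $z_u,z_v$ is $\pm1$, so $|z_uz_v|\le2^r=1/\alpha$ and $g$ is a test. By Observation~\ref{obs:entries},
\[
\val(g)=Q_i\qquad\text{and}\qquad 4^i\,\var(g)=\frac1\Delta\sum_{\{u,v\}\in\Pi_i:\ uv\in G_t}\max\{y_u^2,y_v^2\}.
\]
The test is determined by the triples $(v,z_v,\last_t(v))$ for $v\in S_i$, and $z_v$ has $2(r+1)$ possible values. So, over all executions and all $t$, $y$ and $i$, at most $(3N)^{3s}$ tests arise from sets $S_i$ of size $s$. We apply Lemma~\ref{lemma:tests} to them. With probability at least $1-\frac1{3N}$, for all $t$ and $y$ at once,
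\[
\sum_i4^i|Q_i|\le\frac\alpha\Delta\sum_{uv\in G_t}\max\{y_u^2,y_v^2\}+\alpha\sum_i4^i|S_i|\le\alpha\|y\|^2+\frac43\alpha\|y\|^2 .
\]
In the last step we used that a vertex has at most $\Delta$ edges, and that it lies in $S_i$ only if $i$ is at most its level.

Next we bound the far pairs. If $\cost_t\le1$, then $\sum_u|M_t(u,v)|\le(\deg_{H_t}(v)+\deg_{G_t}(v))/\Delta\le3$ for every $v$. A far pair has $|y_uy_v|\le\alpha\max\{y_u^2,y_v^2\}$. Charging each far pair to its vertex of higher level, we find that the terms $|y_uy_vM_t(u,v)|$ of far pairs add up to at most $3\alpha\|y\|^2$. Altogether,
\[
|y^\top M_ty|\le2\Big(\frac73+3\Big)\alpha\|y\|^2\le11\alpha\|y\|^2 .
\]

Finally, take any $x\in\R^X$. Round each nonzero $x_v$ independently to one of the two adjacent signed powers of two, in such a way that the result $y_v$ has mean $x_v$. Then $\|y\|^2\le4\|x\|^2$. Since $M_t$ has zero diagonal, $x^\top M_tx$ is the mean of $y^\top M_ty$ over this rounding. So $|x^\top M_tx|\le44\alpha\|x\|^2$.
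\end{proof}

The events in \eqref{eq:fresh}, Lemma~\ref{lemma:key} and Lemma~\ref{lemma:spectral} hold together with probability at least $1-1/N$. Since $44\alpha\le\gamma\le1$, they imply both error bounds in Theorem~\ref{thm:additive}.

\paragraph{Analyzing Update Time} We keep the edges of each vertex in a balanced search tree with subtree sizes, and its samples in a doubly linked list. A heap stores the values $|\deg_H(v)-\deg_G(v)|$. Each sample has weight more than $\Delta/(2k)$, and Lemma~\ref{lemma:cost} gives $\deg_{H_t}(v)\le2\Delta$ for all $t$ and $v$. So a refresh removes at most $4k$ samples and adds at most $k$, at a cost of $O(\log N)$ each. Theorem~\ref{thm:additive} follows.

\section{Decremental Covers via Expander Pruning}
\label{sec:cover}
We now split a set of edges into pieces on which additive error is harmless. Weights and directions play no role in this section.

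A \emph{piece} $P$ consists of a set of edges, an integer $\Delta_P$, and a set $X_P$ of \emph{copies} of vertices. A vertex may have several copies. Each edge of $P$ is attached to one copy of each of its endpoints, and each copy has between $1$ and $\Delta_P$ edges. Over time, edges of $P$ become \emph{banned}, and a ban is permanent. Let $X_P^+$ be the set of copies that still have an unbanned edge. For $x\in\R^V$, we give each copy the value of its vertex and define
\[
\spread_P(x)=\Delta_P\cdot\min_{\mu\in\R}\sum_{v\in X_P^+}(x_v-\mu)^2 .
\]

\begin{lemma}
\label{lemma:cover}
For some $R=\poly\log n$ there is a data structure, called a \emph{cover}, with the following properties. Given a set $F$ of at most $n^2$ edges on $V$, it is built in time $R(|F|+1)$, and the construction succeeds with high probability in $n$. If it succeeds, then the following holds for every sequence of deletions from $F$.
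\begin{enumerate}[label=(\alph*)]
\item The initial set $F$ is partitioned into pieces and at most $n$ \emph{loose} edges, and $\sum_P|X_P|\le Rn$.
\item A deletion is processed deterministically in time $R$, and it bans at most $R$ edges.
\item Initially and after every deletion, every $x\in\R^V$ satisfies
\[
\sum_P\spread_P(x)\le R\sum_{uv\in F\text{ not deleted}}(x_u-x_v)^2 .
\]
\end{enumerate}
\end{lemma}

Note that a banned edge still counts on the right-hand side of (c), as long as it has not been deleted.

\subsection{Building the Pieces}
We work in rounds. When at most $n$ edges remain, we declare them loose and stop. Otherwise let $m>n$ be the number of remaining edges, and let $\Delta=\lceil m/n\rceil\ge2$. A vertex with $d$ remaining edges gets $\lceil d/\Delta\rceil$ new copies, and we attach at most $\Delta$ of these edges to each copy. This creates at most $n+2m/\Delta\le3n$ copies.

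Next we replace every copy by a cloud on $\Delta$ \emph{nodes}. Each remaining edge is made to join the clouds of its two copies, and no node is used by two such edges. The resulting graph $K$ has degree at most $10$ and at most $3n\Delta\le6m$ nodes. We apply Theorem~\ref{thm:decomposition} to $K$ with $\psi=\Theta(1/\log^3n)$, chosen so that the number $\kappa$ of edges between parts is at most $m/(2+4/h)$. As $K$ has more than $n$ edges, this succeeds with high probability in $n$.

A node is \emph{stray} if its part contains at most half of its cloud. If a part meets a cloud in a set $S$ with $|S|\le\Delta/2$, then at least $h|S|$ cloud edges leave $S$, and all of them run between parts. Each edge is counted at most twice in this way, so at most $2\kappa/h$ nodes are stray. Call one of the $m$ remaining edges \emph{good} if its two nodes lie in the same part and neither is stray. At most $\kappa+2\kappa/h\le m/2$ of the edges are not good, and we pass them to the next round.

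Each part that contains a good edge gives one piece $P$. It consists of the good edges in that part and their copies, with $\Delta_P=\Delta$. Its \emph{certificate} $K_P$ is the subgraph of $K$ induced by the part. Every copy in $X_P$ has more than $\Delta/2$ of its nodes in $K_P$, so it belongs to only one piece.

There are at most $\lceil\log n\rceil$ rounds, which gives (a) and the bound on the construction time. An edge of $F$ lies in at most one certificate per round.

\subsection{Handling Deletions}
We run Theorem~\ref{thm:pruning} on each certificate. We also regard a node as pruned once it becomes isolated among the unpruned nodes. Since degrees are at most $10$, this changes the bounds only by a constant factor. So there is an integer $\rho=\poly\log n$ with the following property. The certificate $K_P$ supports $|E(K_P)|/\rho$ deletions, each deletion takes time at most $\rho$ and prunes at most $\rho$ nodes, and the unpruned nodes induce a $(1/\rho)$-expander without isolated nodes.

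Algorithm~\ref{alg:delete} handles a deletion. In it, to ban $j$ edges of a set means to ban any $j$ unbanned ones, or all of them if fewer remain. A ban does not change any certificate.

\begin{algorithm}[htb]
\caption{Deleting an edge $e\in F$ from a cover}\label{alg:delete}
\begin{algorithmic}[1]
\State ban $e$ if it belongs to a piece
\For{each piece $P$ whose certificate contains $e$}
\State ban $\rho$ edges of $P$\label{step:budget}
\If{$P$ still has an unbanned edge}
\State delete $e$ from $K_P$ using the pruning algorithm
\For{each newly pruned node that lies in the cloud of a copy $v\in X_P$}
\State ban $4$ edges of $P$ at $v$\label{step:local-ban}
\EndFor
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

If $P$ still has an unbanned edge after $j$ executions of Step~\ref{step:budget}, then $j\rho<|E(K_P)|$. So we never exceed the number of deletions that $K_P$ supports. A deletion bans $O(\rho\log n)$ edges, and with lists of the unbanned edges it takes polylogarithmic time. This gives (b).

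For (c), a piece without unbanned edges has spread $0$. For any other piece $P$, the certificate has received all relevant deletions. Let $v\in X_P^+$. It has at most $\Delta_P$ edges and one of them is unbanned, so by Step~\ref{step:local-ban} fewer than $\Delta_P/4$ of its nodes in $K_P$ are pruned. Hence more than $\Delta_P/4$ of them are unpruned.

Now give every node the value that $x$ has at its original vertex, and apply \eqref{eq:cheeger} to the unpruned part of $K_P$. Cloud edges contribute nothing to the right-hand side, so
\[
\spread_P(x)\le8\rho^2\sum_{uv\in F\cap E(K_P)\text{ not deleted}}(x_u-x_v)^2 .
\]
Each edge lies in at most $\lceil\log n\rceil$ certificates. Summing over the pieces proves (c), and with it Lemma~\ref{lemma:cover}.

\section{$(1\pm\epsilon)$-Approximate Fully Dynamic Algorithm with Worst-Case Update Time}
\label{sec:main}
We now prove Theorem~\ref{thm:main}. We group the edges into $O(\log(2W))$ classes with weights in $(2^{j-1},2^j]$, and output the union of one sparsifier per class. Each class has its own clock, which advances only when an edge of that class is updated. An update thus causes work in one class only. After scaling, it is enough to handle weights in $(1/2,1]$ and times $1,\dots,T$, where $T\le n^c$.

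\subsection{The Algorithm}
A \emph{block} is an interval of times $I=(b-s,b]$, where $s$ is a power of two and $b$ is a positive multiple of $s$. The block is \emph{live} during $(b,b+6s]$. At most six blocks of each length are live at once, so at most $\ell=6(\log T+1)$ blocks are live in total. Each live block $I$ has a cover $\calD_I$, which may still be under construction.

Every edge of $G$ is stored in exactly one location, which is either the \emph{buffer} or a cover. Edges in the buffer belong to $H$ with their own weights. So do edges stored in a cover in which they are loose. For a piece $P$ of $\calD_I$, let $G_P$ be the graph on $X_P$ formed by those edges of $P$ that are currently stored in $\calD_I$. It starts empty. We run Theorem~\ref{thm:additive} on $G_P$ with
\[
\Delta=\Delta_P,\qquad \gamma=\frac{\epsilon}{44\ell R},\qquad N=\poly(n)\text{ sufficiently large}.
\]
Its output $H_P$ is added to $H$, with every copy replaced by its vertex.

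Every edge also has a \emph{stamp}. To \emph{reset} an edge at time $t$, we move it to the buffer, set its stamp to $t$, and record it in a list $\Lambda_t$. For a block $I=(b-s,b]$, let $F_I$ be the set of edges in $\bigcup_{\tau\in I}\Lambda_\tau$ that are in $G$ at the end of time $b$. We store the deletion time of every edge, so $F_I$ can be computed later from the lists. The cover $\calD_I$ is built on $F_I$.

To \emph{feed} an update to $\calD_I$ means the following. If the update deletes an edge of $F_I$, we run Algorithm~\ref{alg:delete} and then reset every newly banned edge that is still in $G$. Otherwise we do nothing. Algorithm~\ref{alg:main} gives the work done at time $t$.

\begin{algorithm}[htb]
\caption{Time $t$ of the Fully Dynamic Algorithm}\label{alg:main}
\begin{algorithmic}[1]
\State apply update $t$ to $G$; reset an inserted edge, and remove a deleted edge from its location
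\For{each live block $I=(b-s,b]$}
\If{$t\le b+s$}
\State do a $1/s$ fraction of the work of computing $F_I$ and building $\calD_I$
\ElsIf{$t\le b+2s$}
\State feed updates $b+2j-1$ and $b+2j$ to $\calD_I$, where $j=t-b-s$\label{step:catch-up}
\Else
\State feed update $t$ to $\calD_I$
\If{$t\le b+3s$}
\State move to $\calD_I$ every edge of $\Lambda_{t-3s}$ that is in $G$ and still has stamp $t-3s$\label{step:move}
\EndIf
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

In Step~\ref{step:catch-up} we have $b+2j\le t$, so both updates have already occurred. At the end of each time $t\in[b+2s,b+6s]$, the cover $\calD_I$ has been fed all updates in $(b,t]$. We then say that it is \emph{up to date}.

\begin{lemma}
\label{lemma:location}
At the end of time $t$, let $e$ be an edge of $G$ with stamp $\tau$. If $t-\tau<3$, then $e$ is in the buffer. Otherwise, let $I$ be the block that contains $\tau$ and whose length $s$ satisfies $3s\le t-\tau<6s$. Then $I$ is live, $\calD_I$ is up to date, and $e$ is stored in $\calD_I$ and is not banned there.
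\end{lemma}
\begin{proof}
The edge entered the buffer at time $\tau$ and has not been reset at any later time. For each power of two $s$, let $I=(b-s,b]$ be the block of length $s$ that contains $\tau$. Then $\tau+3s\in(b+2s,b+3s]$. So if $\tau+3s\le t$, then $e\in F_I$, and Step~\ref{step:move} moves $e$ to $\calD_I$ at time $\tau+3s$. There are no other moves of $e$ after time $\tau$, which gives its location.

If $3s\le t-\tau<6s$, then $b+2s<t<b+6s$, so $I$ is live and $\calD_I$ is up to date. All bans in $\calD_I$ occur after time $b\ge\tau$. A ban of $e$ would therefore have changed its stamp.
\end{proof}

In particular, a cover stores no edges when its block stops being live, and we can discard it without changing $H$.

An edge enters a given cover $\calD_I$ at most once, because after time $b$ its stamp can only change to a value outside $I$. So each $G_P$ undergoes at most $2n^2\le N$ updates. It is a simple graph on at most $3n$ copies, and no copy has more than $\Delta_P$ edges. The hypotheses of Theorem~\ref{thm:additive} are thus met.

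The set $F_I$ is fixed before any random bit for $\calD_I$ is drawn, so the adversary cannot affect whether that construction succeeds. Theorem~\ref{thm:additive} allows updates that depend on the entire past. Over all classes there are $\poly(n)$ covers and pieces. By a union bound, all of them succeed with probability at least $1-n^{-c}$, and we assume this from now on.

\subsection{Bounding Error, Size and Update Time}
Consider the end of some time. In an up-to-date cover, every edge of $F_I$ that has not been deleted is an edge of $G$ of weight more than $1/2$. Hence Lemma~\ref{lemma:cover}(c) gives
\begin{equation}
\label{eq:spread}
\sum_P\spread_P(x)\le2\ell R\cdot x^\top L_Gx\qquad\text{for every }x\in\R^V,
\end{equation}
where $P$ ranges over the pieces of all up-to-date covers. By Lemma~\ref{lemma:location}, all other pieces have an empty $G_P$.

Fix a piece $P$. By Theorem~\ref{thm:additive}, the matrix $L_{H_P}-L_{G_P}$ has norm at most $2\gamma\Delta_P$. It maps constant vectors to zero. All edges of $G_P$ are unbanned and $H_P$ is a subgraph of $G_P$, so the matrix vanishes outside $X_P^+\times X_P^+$. We may therefore shift $x$ by a constant and restrict it to $X_P^+$ without changing the quadratic form. The form thus has absolute value at most $2\gamma\cdot\spread_P(x)$. Edges outside the graphs $G_P$ cause no error, and so
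\[
|x^\top(L_H-L_G)x|\le2\gamma\sum_P\spread_P(x)\le4\gamma\ell R\cdot x^\top L_Gx\le\epsilon\cdot x^\top L_Gx .
\]

For the update time, note that a reset or a move never causes a ban. At one time, each live cover is fed at most two updates. Every list $\Lambda_t$ therefore has at most $R'=1+2\ell R$ entries, and $|F_I|\le R's$ for a block of length $s$. Computing $F_I$, building $\calD_I$ and initializing its local searches takes $\tilde O(s)$ time in total, which is $\tilde O(1)$ per update. At one time there are at most $R'$ resets and $\ell R'$ moves. Each of them, like the removal of a deleted edge, causes at most two updates to graphs $G_P$. One such update takes time $O(k\log N)=\tilde O(\epsilon^{-2})$. The worst-case update time is therefore $\tilde O(\epsilon^{-2})$.

Finally, by Lemma~\ref{lemma:location} the buffer holds at most $3R'$ edges. Each live cover contributes at most $n$ loose edges and $kRn$ samples. So one weight class contributes $\tilde O(n\epsilon^{-2})$ edges to $H$. This completes the proof of Theorem~\ref{thm:main}.

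\section{Fully Dynamic Algorithm for Directed Graphs}
\label{sec:directed}
To prove Theorem~\ref{thm:directed}, we run Algorithm~\ref{alg:main} on the arcs, ignoring directions when we build covers. Only the way we sparsify a digraph $G_P$ changes. As in \cite{CKPPRSV17,Zhao25}, we first sample and then correct the imbalances with a light patch.

\paragraph{Sampling} Split each copy $v\in X_P$ into $v^{\mathrm{out}}$ and $v^{\mathrm{in}}$, and turn each arc $(u,v)$ into the undirected edge $u^{\mathrm{out}}v^{\mathrm{in}}$. The result is a simple bipartite graph, to which we apply Theorem~\ref{thm:additive}. Reading the samples as arcs gives a digraph $H'_P$. Its in-degrees and out-degrees differ from those of $G_P$ by at most $\gamma\Delta_P$. The difference of the two directed adjacency matrices is a submatrix of the difference of the bipartite ones, so it also has norm at most $\gamma\Delta_P$. A directed Laplacian is the out-degree matrix minus the transposed adjacency matrix. Hence $\|\vec L_{H'_P}-\vec L_{G_P}\|\le2\gamma\Delta_P$.

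\paragraph{Patching} Let $Y\subseteq X_P^+$ be the set of copies that are not isolated in $G_P$. Let $b_v$ be the imbalance of $v$ in $G_P$ minus its imbalance in $H'_P$. The vector $b$ vanishes outside $Y$, has sum $0$, and has entries of absolute value at most $B=2\gamma\Delta_P$. Let $C_P$ be the digraph that Lemma~\ref{lemma:patch} maintains for $Y$ and $b$, and let $H_P$ be the union of $H'_P$ and $C_P$.

An update of $G_P$ changes $O(k)$ entries of $b$ and at most two members of $Y$. So it still takes $\tilde O(\epsilon^{-2})$ time. The patch has $O(|X_P|)$ arcs, and it is empty when $G_P$ is empty. An arc between two copies of the same vertex becomes a loop in $H$. It does not affect $\vec L_H$, and we drop it.

\paragraph{Bounding the Error} All weighted in-degrees and out-degrees of $C_P$ are at most $5B$, so $\|\vec L_{C_P}\|\le10B$. The matrix $D_P=\vec L_{H_P}-\vec L_{G_P}$ therefore has norm at most $22\gamma\Delta_P$. It vanishes outside $X_P^+\times X_P^+$. We have $\mathbf 1^\top D_P=0$ because every directed Laplacian has zero column sums, and $D_P\mathbf 1=0$ because the imbalances agree. So we may shift $x$ and $y$ by separate constants and restrict them to $X_P^+$. The Cauchy--Schwarz inequality and \eqref{eq:spread} now give
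\begin{align*}
\big|x^\top(\vec L_H-\vec L_G)y\big|&\le22\gamma\sum_P\sqrt{\spread_P(x)\cdot\spread_P(y)}\\
&\le44\gamma\ell R\sqrt{x^\top L_Gx\cdot y^\top L_Gy}=\epsilon\sqrt{x^\top L_Gx\cdot y^\top L_Gy}.
\end{align*}
This is the bound for one weight class. One more application of Cauchy--Schwarz sums it over the classes, which proves Theorem~\ref{thm:directed}.

\section{Open Problems and Discussions}
\label{sec:open}
We have shown that accuracy $1\pm\epsilon$ against an adaptive adversary is compatible with polylogarithmic worst-case update time, for undirected and for directed graphs. Our algorithms are Monte Carlo. Can the same polylogarithmic bounds be achieved deterministically? The hidden powers of $\log n$ are large, and most of them come from the expander tools. It would be interesting to reach size $O(n\log n/\epsilon^2)$, or to remove the factor $\log(2W)$. Our directed sparsifier contains patch arcs that need not belong to $G$, and we do not know how to avoid them. Lastly, the proof of Lemma~\ref{lemma:cost} uses little beyond a bound on the number of efficient operations in every window. Other dynamic local search algorithms with such a bound may admit worst-case versions as well.

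\begin{thebibliography}{99}

\bibitem{ADKKP16} I.~Abraham, D.~Durfee, I.~Koutis, S.~Krinninger, and R.~Peng. On fully dynamic graph sparsifiers. In {\em FOCS}, 2016. arXiv:1604.02094.

\bibitem{ASR26} Adaptive sparsifier revisited: $(1\pm\epsilon)$-approximate, fast, and simple. arXiv:2612.15095, 2026.

\bibitem{AY26} S.~Assadi and H.~Yazdanyar. Fully dynamic algorithms for coloring triangle-free graphs. arXiv:2604.20648, 2026.

\bibitem{BSS12} J.~Batson, D.~A. Spielman, and N.~Srivastava. Twice-Ramanujan sparsifiers. {\em SIAM J. Comput.}, 41(6), 2012.

\bibitem{BKMNSS22} A.~Beimel, H.~Kaplan, Y.~Mansour, K.~Nissim, T.~Saranurak, and U.~Stemmer. Dynamic algorithms against an adaptive adversary: Generic constructions and lower bounds. In {\em STOC}, 2022. arXiv:2111.03980.

\bibitem{BBG22} A.~Bernstein, J.~van~den Brand, M.~Probst~Gutenberg, D.~Nanongkai, T.~Saranurak, A.~Sidford, and H.~Sun. Fully-dynamic graph sparsifiers against an adaptive adversary. In {\em ICALP}, 2022. arXiv:2004.08432.

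\bibitem{BL06} Y.~Bilu and N.~Linial. Lifts, discrepancy and nearly optimal spectral gap. {\em Combinatorica}, 26(5), 2006.

\bibitem{CGLNPS20} J.~Chuzhoy, Y.~Gao, J.~Li, D.~Nanongkai, R.~Peng, and T.~Saranurak. A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond. In {\em FOCS}, 2020.

\bibitem{CKPPRSV17} M.~B. Cohen, J.~Kelner, J.~Peebles, R.~Peng, A.~B. Rao, A.~Sidford, and A.~Vladu. Almost-linear-time algorithms for Markov chains and new spectral primitives for directed graphs. In {\em STOC}, 2017.

\bibitem{DS87} P.~F. Dietz and D.~D. Sleator. Two algorithms for maintaining order in a list. In {\em STOC}, 1987.

\bibitem{GKPZZ26} G.~Goranci, R.~Kyng, M.~Probst~Gutenberg, Y.~Zhao, and G.~Z\"ocklein. An online sparsification algorithm from the book. arXiv:2607.23098, 2026.

\bibitem{GKLX20} X.~Guo, J.~Kulkarni, S.~Li, and J.~Xian. The power of recourse: Better algorithms for facility location in online and dynamic models. arXiv preprint, February 2020.

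\bibitem{HMRST26} B.~Haeupler, S.~Mitrovi\'c, S.~Ramachandran, W.-H. Sheu, and R.~Tarjan. Dynamic construction of the Lov\'asz local lemma. arXiv:2604.20836, 2026.

\bibitem{MPS25} S.~Meierhans, M.~Probst~Gutenberg, and T.~Saranurak. Expander pruning with polylogarithmic worst-case recourse and update time. In {\em SODA}, 2026. arXiv:2504.00544.

\bibitem{OvL81} M.~H. Overmars and J.~van Leeuwen. Worst-case optimal insertion and deletion methods for decomposable searching problems. {\em Inf. Process. Lett.}, 12(4), 1981.

\bibitem{SW19} T.~Saranurak and D.~Wang. Expander decomposition and pruning: Faster, stronger, and simpler. In {\em SODA}, 2019. arXiv:1812.08958.

\bibitem{SS11} D.~A. Spielman and N.~Srivastava. Graph sparsification by effective resistances. {\em SIAM J. Comput.}, 40(6), 2011.

\bibitem{ST11} D.~A. Spielman and S.-H. Teng. Spectral sparsification of graphs. {\em SIAM J. Comput.}, 40(4), 2011.

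\bibitem{Zhao25} Y.~Zhao. Fully dynamic spectral and cut sparsifiers for directed graphs. arXiv preprint, 2025.

\end{thebibliography}

\appendix
\section{Proofs of Useful Lemmas}
\label{appendix:helpers}

\begin{proof}[Proof of Lemma~\ref{lemma:martingale}]
For $|\xi|\le1$ we have $e^\xi\le1+\xi+\xi^2$. Hence $\E_j[e^{\xi_j}]\le\exp(\E_j\xi_j+\E_j[\xi_j^2])$. Taking conditional expectations one variable at a time, from the last to the first, gives
\[
\E\exp\Big(\sum_j\big(\xi_j-\E_j\xi_j-\E_j[\xi_j^2]\big)\Big)\le1 .
\]
By Markov's inequality, the exponent exceeds $z$ with probability at most $e^{-z}$. The same holds for the variables $-\xi_j$, and a union bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:patch}]
Keep the points of $Y$ as the nodes of an AVL tree, and store at each node the sum of $b$ over its subtree. Let $f_v\in[0,B)$ be the sum at $v$, reduced modulo $B$. At the root we have $f_v=0$. Every other node $v$ sends an arc of weight $f_v$ to its parent. The imbalance that $v$ still lacks is
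\[
b_v-f_v+\sum_{u\text{ child of }v}f_u .
\]
This number is a multiple of $B$ and lies strictly between $-2B$ and $3B$. So it equals $m_vB$ for some $m_v\in\{-1,0,1,2\}$. The values $m_v$ add up to $0$.

Give $v$ exactly $|m_v|$ tokens with the sign of $m_v$, and keep a perfect matching between the positive and the negative tokens. For each matched pair, add an arc of weight $B$ from the owner of the positive token to the owner of the negative one. Now every $v$ has imbalance $b_v$, at most three tree arcs and at most two token arcs.

A batch of $j$ changes affects the parent, the children or the stored sum of $O(j\log N)$ nodes. After the batch, we recompute the tree arcs and tokens of these nodes and of their parents. We also discard the arcs and tokens of removed points. This leaves $O(j\log N)$ unmatched tokens, equally many of each sign, and we match them arbitrarily. Subtree sums have absolute value at most $NB$, so a reduction modulo $B$ takes $O(\log N)$ arithmetic operations. The batch therefore takes $O(j\log^2N)$ time.
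\end{proof}

\end{document}
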